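# Thermal Runaway in the Hydrodynamic Limit of the Landau and Boltzmann Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the compressible Euler limit, solutions of the Landau and Boltzmann equations approach a local Maxwellian. The known error bounds exceed the Maxwellian itself beyond speeds of order $\sqrt{\log(1/\varepsilon)}$, where $\varepsilon$ is the Knudsen number. We determine the distribution of faster particles. For the Landau–Coulomb equation with a temperature gradient, the local Maxwellian is accurate precisely below the speed $\varepsilon^{-1/6}$. At that speed it is multiplied by a universal profile. At the speed $\varepsilon^{-1/4}$ the solution obeys a pointwise large deviation principle, whose rate function is the maximal subsolution of a Hamilton–Jacobi equation. This establishes, for the nonlinear equation, the thermal runaway predicted by Gurevich and Istomin in 1979. For hard spheres we find an explicit rate function at the speed $\varepsilon^{-1/2}$. As a consequence, the factor $2$ in the temperature restriction of Guo, Jang and Jiang is optimal for their estimate.

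## 1. Introduction

### 1.1. Landau Equation

A plasma with a short mean free path stays near local equilibrium and moves as an Euler fluid. The free path of an individual particle, however, grows like the fourth power of its speed. Gurevich and Istomin [16] predicted that fast particles therefore stream from hot regions into cold ones, where they exponentially outnumber the Maxwellian population. They called this effect *thermal runaway*. To our knowledge it has not been proved, and even the range of speeds in which the local Maxwellian approximates the solution has remained open.

We settle both questions for the equation

$$\partial_tF^\varepsilon+v\cdot\nabla_xF^\varepsilon+K^\varepsilon\cdot\nabla_vF^\varepsilon=\frac1\varepsilon\Big[(\Phi*_vF^\varepsilon):\nabla_v^2F^\varepsilon+8\pi(F^\varepsilon)^2\Big],\qquad \Phi(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big),\tag{1.1}$$

on $[0,t_*]\times\mathbb R^3\times\mathbb R^3$. The bracket is the Landau–Coulomb operator in non-divergence form. The force $K^\varepsilon(t,x,v)$ is continuous and satisfies $|K^\varepsilon|\le C\langle v\rangle$ uniformly in $\varepsilon$. It may be zero, or the Lorentz force of bounded self-consistent fields. A function is called *classical* if it is continuous together with its derivatives $\partial_t,\nabla_x,\nabla_v,\nabla_v^2$.

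When $K^\varepsilon=0$, the fluid limit is the Euler system

$$\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla(\rho T)=0,\qquad(\partial_t+u\cdot\nabla)T+\tfrac23T\,\nabla\cdot u=0,\tag{1.2}$$

with local Maxwellian

$$M=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2T}\Big).$$

**Theorem 1.1** (Theorem 1.1 of [21]). *Let $K^\varepsilon=0$, and let $(\rho,u,T)$ be a smooth solution of (1.2) which is a sufficiently small Sobolev perturbation of a constant state. Let the initial data be nonnegative and given by a Hilbert expansion $M+\sum_{n=1}^{2k-1}\varepsilon^nF_n+\varepsilon^kF_R$, with $k\ge3$, smooth coefficients, and a remainder bounded in the energy norm of [21]. For small $\varepsilon$, (1.1) has a smooth solution $F^\varepsilon\ge0$ of this form, with $\sum_{i\le2}\varepsilon^i\|\nabla_x^i(M^{-1/2}F_R)\|_{L^2}^2\le C$. In particular,*

$$\sup_{0\le t\le t_*}\big\|M^{-1/2}(F^\varepsilon-M)\big\|_{H^2_xL^2_v}\le C\varepsilon.\tag{1.3}$$

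Our results apply to these solutions, but need much less. Throughout the paper we assume only that $(\rho,u,T)$ is $C^2$ on $[0,t_*]\times\mathbb R^3$ and bounded with its derivatives up to order two, with

$$\rho\ge\rho_->0,\qquad 0<T_-\le T\le T_+.$$

There is no smallness condition, and periodic flows are included. For some fixed $c_0>0$, we measure convergence by

$$\eta_\varepsilon:=\sup_{t,x}\big\|e^{c_0|v|^2}(F^\varepsilon-M)\big\|_{L^2_v}.$$

For small $c_0$, (1.3) gives $\eta_\varepsilon=O(\varepsilon)$.

For $E\ge0$ define

$$S(t,x,E):=\inf\int_0^{s_1}\frac{\big(\dot Y(s)+\rho(t,X(s))\big)^2}{4\,\rho(t,X(s))\,T(t,X(s))}\,ds.\tag{1.4}$$

The infimum is over $s_1\ge0$ and Lipschitz paths $(X,Y):[0,s_1]\to\mathbb R^3\times[0,\infty)$ such that

$$|\dot X|\le Y,\qquad Y(0)=0,\qquad (X,Y)(s_1)=(x,E).$$

**Theorem 1.2.** *Let $F^\varepsilon\ge0$ be classical solutions of (1.1) with $\eta_\varepsilon\to0$. Then, locally uniformly in $(t,x,w)\in(0,t_*]\times\mathbb R^3\times\mathbb R^3$,*

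$$\lim_{\varepsilon\to0}\,-\varepsilon^{1/2}\log F^\varepsilon(t,x,\varepsilon^{-1/4}w)=S\big(t,x,\tfrac12|w|^2\big).$$

The local Maxwellian would give the rate $E/T(t,x)$. We show in Lemma 4.1 that $S<E/T$ for every $E>0$ wherever $\nabla_xT\ne0$. We also show that $S/E\to1/T_{\max}(t)$ as $E\to\infty$, where $T_{\max}(t)=\sup_yT(t,y)$. The far tail at every point thus has the temperature of the hottest part of the flow.

Local equilibrium already fails at lower speeds. Put

$$v-u=r\omega,\quad \omega\in\mathbb S^2,\qquad g:=-\frac{\nabla_xT}{24\rho T^2}.$$

For $y\in\mathbb R^3$ define

$$\mathfrak h(y,\omega):=\sum_{n\ge0}\mathfrak h_n,\qquad \mathfrak h_0=1,\qquad \mathfrak h_n=\big(n-\tfrac1{12}\Delta_\omega\big)^{-1}\big[(y\cdot\omega)\,\mathfrak h_{n-1}\big],\tag{1.5}$$

where $\Delta_\omega$ is the Laplacian on the sphere. This function is smooth and positive, and $\mathfrak h=1+\frac67\,y\cdot\omega+O(|y|^2)$; see the Appendix.

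**Theorem 1.3.** *Let $F^\varepsilon\ge0$ be classical solutions of (1.1) with $\eta_\varepsilon=O(\varepsilon^{1/2})$.*

*(i) For any $t_1>0$ and $L>0$ there is $C$ such that, for small $\varepsilon$,*

$$\Big|\frac{F^\varepsilon}{M}-\mathfrak h(\varepsilon r^6g,\omega)\Big|\le C\varepsilon^{1/6}\qquad\text{for }t_1\le t\le t_*,\quad x\in\mathbb R^3,\quad r\le L\varepsilon^{-1/6}.$$

*(ii) If $\varepsilon^{-1/6}\ll r_\varepsilon\ll\varepsilon^{-1/4}$, then for every $t\in(0,t_*]$ and every $x$, uniformly in $\omega$,*

$$\lim_{\varepsilon\to0}\frac1{\varepsilon r_\varepsilon^6}\log\frac{F^\varepsilon}{M}(t,x,u+r_\varepsilon\omega)=\frac{|\nabla_xT|}{24\rho T^2}(t,x).$$

Suppose $\nabla_xT$ does not vanish identically for $t\ge t_1$. Part (i) then shows that $F^\varepsilon/M\to1$ uniformly on $\{t\ge t_1,\ r\le r_\varepsilon\}$ if and only if $r_\varepsilon=o(\varepsilon^{-1/6})$.

### 1.2. Boltzmann Equation

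For hard spheres the free path stays bounded at high speed, and the transition is different. Consider

$$\partial_tF^\varepsilon+v\cdot\nabla_xF^\varepsilon=\frac1\varepsilon\big[Q^+(F^\varepsilon,F^\varepsilon)-\nu F^\varepsilon\big],\qquad \nu=\int|v-v_*|F^\varepsilon(v_*)\,dv_*,\tag{1.6}$$

where

$$Q^+(F,F)=\frac1{4\pi}\int_{\mathbb R^3}\int_{\mathbb S^2}|v-v_*|F(v')F(v_*')\,d\sigma\,dv_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .$$

Solutions are understood to be continuous and to satisfy (1.6) along characteristics.

**Theorem 1.4** (Theorem 1.2 of [15]). *Let $(\rho,u,T)$ be a smooth solution of (1.2), with density bounded below and*

$$\sup T<2\inf T.\tag{1.7}$$

*Consider nonnegative data $M+\sum_{n=1}^5\varepsilon^nF_n+\varepsilon^3F_R$, and let $\beta\ge7$. If*

$$\|M^{-1/2}F_R\|_{L^2}+\varepsilon^{3/2}\|\langle v\rangle^\beta M^{-1/2}F_R\|_{L^\infty}$$

*is initially bounded, then for small $\varepsilon$ it stays bounded on $[0,t_*]$ along the solution of (1.6). In particular,*

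$$\sup_{t,x,v}M^{-1/2}|F^\varepsilon-M|\le C\varepsilon.\tag{1.8}$$

In [15], condition (1.7) is expressed through a global Maxwellian that is bounded by a multiple of $M$.

Let $d_t(x,y)$ be the optical distance, that is, the infimum of $\int\rho(t,X)\,|dX|$ over paths from $y$ to $x$. Set

$$S_B(t,x,E):=\inf_{y\in\mathbb R^3}\Big\{\frac E{T(t,y)}+d_t(x,y)\Big\}.\tag{1.9}$$

**Theorem 1.5.** *Let $F^\varepsilon\ge0$ solve (1.6), and assume that $\sup_{t,x,v}e^{c_0|v|^2}|F^\varepsilon-M|\to0$ for some $c_0>0$. Then, locally uniformly in $(0,t_*]\times\mathbb R^3\times\mathbb R^3$,*

$$\lim_{\varepsilon\to0}\,-\varepsilon\log F^\varepsilon(t,x,\varepsilon^{-1/2}w)=S_B\big(t,x,\tfrac12|w|^2\big).$$

Here the runaway has a sharp onset. We have $S_B(t,\cdot,E)\equiv E/T(t,\cdot)$ exactly when $E/T$ is $1$-Lipschitz for $d_t$, that is, when $E\le\inf_x\rho T^2/|\nabla_xT|$.

**Corollary 1.6.** *Suppose that $\sup_xT(t,x)>2\inf_xT(t,x)$ at some time $t\in(0,t_*]$. Under the hypotheses of Theorem 1.2 (with $\lambda=\varepsilon^{-1/4}$) or of Theorem 1.5 (with $\lambda=\varepsilon^{-1/2}$), there is $c>0$ such that, for small $\varepsilon$,*

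$$\big\|M^{-1/2}(F^\varepsilon-M)(t)\big\|_{L^p_{x,v}}\ge e^{c\lambda^2},\qquad1\le p\le\infty.$$

*For such a flow, no family of nonnegative solutions makes the left side of (1.3), respectively (1.8), tend to zero. In particular, the factor $2$ in Theorem 1.4 cannot be increased.*

### 1.3. Background and Literature

The Euler limit of the Boltzmann equation was proved by Nishida [24] for analytic data and by Caflisch [5] through the Hilbert expansion. Guo–Jang–Jiang [15] obtained the pointwise estimate (1.8). For the Landau–Coulomb equation, the limit is due to Duan–Yang–Yu [7] and Lei–Liu–Xiao–Zhao [21].

Expansions around a local Maxwellian meet the cubic growth of $(\partial_t+v\cdot\nabla_x)\log M$. The usual remedy is to measure large velocities in a weaker norm. The recent work of Jiang–Shao–Wei–Zhang–Zhou [19], for instance, uses a weight that is Gaussian up to a logarithmic energy and polynomial beyond. Such estimates do not identify the tail: an error $O(\varepsilon^N)M^{1/2}$ is smaller than $M$ only for $|v|^2\lesssim\log(1/\varepsilon)$.

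At fixed Knudsen number, pointwise tail bounds are well developed. For the Boltzmann equation we refer to Arkeryd [1], Gamba–Panferov–Villani [12], Pulvirenti–Wennberg [25] and Mouhot [23]. For the Landau equation we refer to Cameron–Silvestre–Snelson [6], Henderson–Snelson–Tarfulea [18], Snelson–Solomon [26] and Golding–Henderson–Silvestre [13]. These works do not give matching upper and lower exponents as $\varepsilon\to0$.

In plasma physics, the two Coulomb velocity scales and the exponential ansatz for the tail go back to the formal analysis of Gurevich–Istomin [16]; see also Krasheninnikov [20]. Our contribution is their proof for the nonlinear equation and general three-dimensional flows, including the global description (1.4). Nonlocal tails also affect fusion rates, as discussed by Molvig et al. [22] and Fetsch–Fisch [10]. Runaway driven by an external electric field is a different effect, studied by He–Höfer–Ji–Winter [17].

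Finally, $S$ is a quasipotential in the sense of Freidlin–Wentzell [11]. We use the viscosity approach to large deviations of Evans–Ishii [9], the half-relaxed limits of Barles–Perthame [3], and perturbed test functions in the spirit of Evans [8]. Hamilton–Jacobi limits of linear kinetic equations were obtained by Bouin–Calvez–Grenier–Nadin [4].

## 2. Formulation and Discussion

### 2.1. Formulation for the Landau Equation

Let $\xi=v-u=r\omega$ and $f(t,x,\xi)=F^\varepsilon(t,x,u+\xi)$. Put $A=\Phi*F^\varepsilon$ and $A_M=\Phi*M$. We regard $M$, $A$ and $A_M$ as functions of $v$ or of $\xi$, as convenient. In the new variables the transport operator is

$$\mathcal D=\partial_t+(u+\xi)\cdot\nabla_x+b\cdot\nabla_\xi,\qquad b=K^\varepsilon-\partial_tu-(v\cdot\nabla_x)u,\qquad|b|\le C\langle\xi\rangle.$$

Define the linear operators

$$\mathcal L_0=\mathcal D-\varepsilon^{-1}A:\nabla_\xi^2,\qquad \mathcal L=\mathcal L_0-8\pi\varepsilon^{-1}f.$$

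Then $\mathcal Lf=0$ and $\mathcal L_0f\ge0$.

#### 2.1.1. Notation and Convention

Constants $c,C$ do not depend on $\varepsilon$. We take $\varepsilon$ small after all other parameters have been fixed. We write $\langle v\rangle=(1+|v|^2)^{1/2}$, and in Sections 3–6

$$\lambda=\varepsilon^{-1/4},\qquad w=\xi/\lambda,\qquad E=\tfrac12|w|^2,\qquad\psi^\varepsilon(t,x,w)=-\lambda^{-2}\log f(t,x,\lambda w).$$

For $t\in(0,t_*]$, let $\overline\psi(t,x,w)$ and $\underline\psi(t,x,w)$ be the upper and lower limits of $\psi^\varepsilon(t',x',w')$ as $\varepsilon\to0$ and $(t',x',w')\to(t,x,w)$ with $t'\le t_*$. They are upper and lower semicontinuous, respectively.

#### 2.1.2. Key Proposition

**Proposition 2.1.** *Under the hypotheses of Theorem 1.2, $\ \overline\psi\le S(t,x,E)\le\underline\psi$.*

Since $\underline\psi\le\overline\psi$, the three functions coincide. Hence $S$ is continuous and $\psi^\varepsilon\to S$ locally uniformly. The shift $u/\lambda$ tends to zero, so Theorem 1.2 follows.

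### 2.2. Formulation for the Boltzmann Equation

In Section 7 we take $\psi^\varepsilon=-\varepsilon\log F^\varepsilon(t,x,\varepsilon^{-1/2}w)$, with $\overline\psi$ and $\underline\psi$ defined as above. Theorem 1.5 reduces in the same way to the following statement.

**Proposition 2.2.** *Under the hypotheses of Theorem 1.5, $\ \overline\psi\le S_B(t,x,\frac12|w|^2)\le\underline\psi$.*

### 2.3. Technical Overview

Transport acts on a Gaussian with variable temperature at the rate $r^3$. Coulomb collisions correct a wrong temperature in the exponent at the rate $(\varepsilon r)^{-1}$, and they correct a slowly varying prefactor at the rate $(\varepsilon r^3)^{-1}$. The two balances give $r\sim\varepsilon^{-1/4}$ and $r\sim\varepsilon^{-1/6}$.

We let the weight depend on position and energy, and choose it so that collisions just compensate the cubic growth. For $e^{-\lambda^2\varphi(x,E)}$ this requires $H(x,E,\nabla_x\varphi,\partial_E\varphi)\le0$, where

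$$H(x,E,p,q)=E|p|+\rho\,(Tq^2-q).\tag{2.1}$$

The largest such $\varphi$ is $S$, which gives the upper bound on $f$. Time derivatives are of lower order, so a time-dependent term in the exponent removes the influence of earlier times.

The lower bound is harder. Transport produces $E\,\omega\cdot p$ rather than $E|p|$, and there is no diffusion in $x$. We must show that particles can select the best direction at no exponential cost. We add a small angular corrector to the test function. The large factor $\lambda^2$ forces every contact point to one of its two critical directions. We make the corrector sharply curved at the unfavorable direction, which excludes it, and almost flat at the favorable one.

For hard spheres, $S_B$ is concave in the energy and hence subadditive under collisions. Its spatial Lipschitz constant matches the loss rate. These facts give the upper bound. The lower bound combines heating at one point, free flight, and small deflections.

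Section 3 collects estimates on the coefficients and on $f$. Section 4 studies $S$. Sections 5 and 6 prove Proposition 2.1 and Theorem 1.3. Section 7 treats the Boltzmann equation and proves Corollary 1.6.

## 3. Preliminaries

In this section we assume only that $\eta=\eta_\varepsilon\to0$.

**Lemma 3.1.** *We have $A_M=\alpha_1\,\omega\otimes\omega+\alpha_2(I-\omega\otimes\omega)$, where for $r\ge1$*

$$\alpha_1=\frac{2\rho T}{r^3}\big(1+O(r^{-2})\big),\qquad\alpha_2=\frac\rho r\big(1+O(r^{-2})\big).\tag{3.1}$$

*For all $v,p\in\mathbb R^3$,*

$$A_Mp\cdot p\approx\langle v\rangle^{-3}\big(|p|^2+|v\times p|^2\big),\qquad|(A-A_M)p\cdot p|\le C\eta\,A_Mp\cdot p.\tag{3.2}$$

*In particular, for $r\ge1$,*

$$|A-A_M|+|(A-A_M)\xi|+|(A-A_M)\xi\cdot\xi|\le C\eta/r.\tag{3.3}$$

*Proof.* We have $\Phi(z)p\cdot p=|z|^{-3}|z\times p|^2$. Since $M$ is radial in $\xi$, the matrix $A_M$ has the stated form, with

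$$\alpha_1=\int\frac{|\omega\times\xi_*|^2}{|\xi-\xi_*|^3}M(\xi_*)\,d\xi_*,\qquad\alpha_1+2\alpha_2=2\int\frac{M(\xi_*)}{|\xi-\xi_*|}\,d\xi_*.$$

The region $|\xi_*|>r/2$ contributes an exponentially small amount. On its complement we expand the denominators, and the first-order terms vanish by oddness. This gives (3.1).

Both eigenvalues are positive and continuous, so $A_Mp\cdot p\approx\langle\xi\rangle^{-3}(|p|^2+|\xi\times p|^2)$. A bounded shift of $\xi$ changes this expression by a bounded factor. This proves the first part of (3.2).

For the second part, put $z=v-v_*$. Where $|z|\ge\langle v\rangle/4$, use $|z\times p|^2\le2|v\times p|^2+2|v_*|^2|p|^2$. Where $|z|<\langle v\rangle/4$, we have $\langle v_*\rangle\ge\langle v\rangle/2$. Since $|z|^{-1}\in L^2_{\rm loc}$, the Cauchy–Schwarz inequality bounds this contribution by $C\eta e^{-c|v|^2}|p|^2$.

Finally, (3.2) implies

$$|(A-A_M)p\cdot p'|\le C\eta(A_Mp\cdot p)^{1/2}(A_Mp'\cdot p')^{1/2}.$$

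As $|A_M|+A_M\xi\cdot\xi\le C/r$, we obtain (3.3). ∎

We next make the convergence pointwise. We use the local upper bound of Golse–Imbert–Mouhot–Vasseur [14]. Suppose that $Z$ is a continuous weak solution of

$$(\partial_t+v\cdot\nabla_x)Z=\nabla_v\cdot(a\nabla_vZ)+a'\cdot\nabla_vZ+\Sigma\quad\text{in }Q_1=(-1,0]\times B_1\times B_1,$$

where $a$ is symmetric, $C_0^{-1}I\le a\le C_0I$ and $|a'|\le C_0$. Then

$$|Z(0,0,0)|\le C(C_0)\big(\|Z\|_{L^2(Q_1)}+\|\Sigma\|_{L^\infty(Q_1)}\big).\tag{3.4}$$

The rescaling below follows the method of [6, 26].

**Lemma 3.2.** *There are $0<q_0\le1/(8T_+)$ and $C_1>0$ such that, with $\delta:=\eta+\varepsilon$,*

$$|f-M|\le C\delta\,e^{-q_0r^2/2},\qquad f\le C_1e^{-q_0r^2/2}\qquad\text{for }\varepsilon\le t\le t_*.\tag{3.5}$$

*Proof.* Let $q_0=\min\{c_0/2,\,1/(8T_+)\}$ and $Z=F^\varepsilon-M$. Since $A_M:\nabla_v^2M+8\pi M^2=0$,

$$\varepsilon(\partial_t+v\cdot\nabla_x)Z=\nabla_v\cdot(A\nabla_vZ)+(B-\varepsilon K^\varepsilon)\cdot\nabla_vZ+\Sigma,$$

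where

$$B=2\frac{z}{|z|^3}*F^\varepsilon,\qquad|\Sigma|\le8\pi(F^\varepsilon+M)|Z|+C\delta e^{-q_0|v|^2}.$$

For $N\ge1$ put

$$\zeta=\min\big\{1,\ (t/\varepsilon)^{1/2},\ (N-|x|-|v|)_+\big\},\qquad D=\max\,\zeta^2e^{q_0|v|^2}|Z|.$$

We may assume $D>0$. Let the maximum be attained at $(t_0,x_0,v_0)$, where $\zeta=\zeta_0$. For a constant $0<\theta\le1/8$, set

$$\varrho=\theta\,\zeta_0\,\langle v_0\rangle^{-3}(1+D)^{-1/2}.$$

On the set where $0\le t_0-t\le\varepsilon\varrho^2$ and $|x-x_0|,|v-v_0|\le2\varrho$, we have $\zeta\ge\zeta_0/2$. On this set, therefore,

$$|Z|\le C\zeta_0^{-2}De^{-q_0|v_0|^2},\qquad\varrho^2(F^\varepsilon+M)\le C\theta^2\langle v_0\rangle^{-6}.\tag{3.6}$$

Split the integral defining $B$ at $|z|=\varrho$. At points of the same set with $|v-v_0|\le\varrho$, this gives

$$\varrho|B|\le C\langle v_0\rangle^{-6}+C\varrho^{1/2}\le C\langle v_0\rangle^{-3/2}.$$

Let $P$ be the positive symmetric matrix with $|Pp|^2=\langle v_0\rangle^{-3}(|p|^2+|v_0\times p|^2)$. Then $|P|\le1$, $|P^{-1}|\le\langle v_0\rangle^{3/2}$ and $\det P=\langle v_0\rangle^{-5/2}$. Change variables by

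$$t=t_0+\varepsilon\varrho^2t',\qquad x=x_0+\varepsilon\varrho^2t'v_0+\varepsilon\varrho^3Px',\qquad v=v_0+\varrho Pv'.$$

On $Q_1$ the new diffusion matrix $P^{-1}AP^{-1}$ is uniformly elliptic by (3.2). The new drift $\varrho P^{-1}(B-\varepsilon K^\varepsilon)$ is uniformly bounded, and the new source is $\varrho^2\Sigma$. Moreover,

$$\|Z\|_{L^2(Q_1)}\le C(\varrho^3\det P)^{-1/2}\eta e^{-c_0|v_0|^2}\le C_\theta\,\zeta_0^{-3/2}(1+D)^{3/4}\eta\,e^{-q_0|v_0|^2}.$$

By (3.4) and (3.6),

$$D\le C_\theta\,\eta(1+D)^{3/4}+C\theta^2D+C\delta,$$

with $C$ independent of $\theta$. Taking first $\theta$ and then $\varepsilon$ small gives $D\le C\delta$, uniformly in $N$. Let $N\to\infty$ and use $|v|^2\ge r^2/2-|u|^2$. ∎

We will use the comparison principle for $\mathcal L_0$ and $\mathcal L$ on shells

$$[t_a,t_b]\times\mathbb R^3_x\times\{r_1\le r\le r_2\},\qquad t_a\ge\varepsilon.$$

It states that a bounded classical supersolution is nonnegative if it is nonnegative on the parabolic boundary $\{t=t_a\}\cup\{r=r_1\}\cup\{r=r_2\}$. For fixed $\varepsilon$ all coefficients are bounded on the shell. One adds $\kappa e^{C_\varepsilon t}\langle x\rangle^2$, rules out a first zero, and lets $\kappa\to0$.

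For fixed $q>0$ and $r\ge1$, Lemma 3.1 gives

$$e^{qr^2/2}\mathcal L_0\,e^{-qr^2/2}=\frac{2\rho q}{\varepsilon r}\big[1-qT+O(r^{-2}+\delta)\big]+O(r^2).\tag{3.7}$$

**Lemma 3.3.** *Let $q_1=2/T_-$. There is $c>0$ such that, for any $t_1>0$, $L\ge1$ and small $\varepsilon$,*

$$f\ge c\,e^{-q_1r^2/2}\qquad\text{for }t_1\le t\le t_*,\quad r\le L\lambda.$$

*Proof.* Fix $R$ so that the bracket in (3.7), with $q=q_1$, is at most $-1/2$ for $r\ge R$. By (3.5), $f\ge2c>0$ for $r\le R$ and $t\ge\varepsilon$.

Given $t_0\ge t_1$, put $\tau=t_1/2$, $N=2q_1L^2\lambda^2$ and

$$W=2c\Big[\exp\Big(-\frac{q_1r^2}2-\frac{N(t_0-t)}\tau\Big)-e^{-N}\Big].$$

Consider the shell $t_0-\tau\le t\le t_0$, $R\le r\le2L\lambda$. There $\mathcal L_0W\le0$, because $N/\tau+r^2=O(\lambda^2)$ while $(\varepsilon r)^{-1}\ge\lambda^3/(2L)$. We have $W\le f$ at $r=R$, and $W\le0$ on the rest of the parabolic boundary. Hence $f\ge W$. At $t=t_0$ and $r\le L\lambda$ this gives the claim. ∎

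Lemmas 3.2 and 3.3 show that

$$q_0E\le\underline\psi\le\overline\psi\le q_1E.\tag{3.8}$$

**Lemma 3.4.** *Let $n\in\mathbb S^2$, $\mu=\omega\cdot n$ and $\psi=\varphi(t,x,E)-G(\mu)$. Assume that $\varphi$ and $G$ are smooth with bounded first and second derivatives. Then, uniformly for $E$ in compact subsets of $(0,\infty)$,*

$$\begin{aligned}-\frac{|w|}{2\lambda^3}\,e^{\lambda^2\psi}\mathcal L_0e^{-\lambda^2\psi}={}&E\,\omega\cdot\nabla_x\varphi+\rho\,(T\varphi_E^2-\varphi_E)+o(1)\\&+\frac\rho{4E}\Big[(1+o(1))\lambda^2(1-\mu^2)G'^2+(1-\mu^2)G''-2\mu G'\Big].\end{aligned}\tag{3.9}$$

*Proof.* Since $\varepsilon^{-1}=\lambda^4$,

$$-\lambda^{-3}e^{\lambda^2\psi}\mathcal L_0e^{-\lambda^2\psi}=\lambda^{-1}\mathcal D\psi+\lambda^3A\nabla_w\psi\cdot\nabla_w\psi-\lambda A:\nabla_w^2\psi.$$

The first term is $w\cdot\nabla_x\varphi+O(\lambda^{-1})$. By (3.1) and (3.2), the second is

$$(1+o(1))\Big[\frac{2\rho T}{|w|}\varphi_E^2+\frac{\lambda^2\rho}{|w|^3}(1-\mu^2)G'^2\Big].$$

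Finally, $\lambda A=\rho|w|^{-1}(I-\omega\otimes\omega)+o(1)$, and

$$(I-\omega\otimes\omega):\nabla_w^2\psi=2\varphi_E-|w|^{-2}\big[(1-\mu^2)G''-2\mu G'\big].$$

Adding the three terms gives (3.9). ∎

For $\Lambda>0$ and $j\in\mathbb N$, our angular correctors are

$$G_j(\mu)=-\frac\Lambda je^{-j(1+\mu)}.\tag{3.10}$$

On $[-1,1]$ they satisfy $-\Lambda/j\le G_j<0$ and $G_j'>0$. At the two poles, $G_j'(-1)=\Lambda$ and $G_j'(1)=\Lambda e^{-2j}$.

## 4. The Rate Function

In this section $t$ is fixed and omitted. Put $\ell(x,a)=(a+\rho(x))^2/(4\rho(x)T(x))$. The Hamiltonian (2.1) is convex in $(p,q)$, and

$$H(x,E,p,q)=\max\big\{p\cdot y+qa-\ell(x,a):\ |y|\le E,\ a\in\mathbb R\big\}.\tag{4.1}$$

A *subsolution* is a locally Lipschitz function $U$ on $\mathbb R^3\times(0,\infty)$ with $H(x,E,\nabla U)\le0$ almost everywhere. Here $\nabla=(\nabla_x,\partial_E)$.

The inequality $H\le0$ forces $0\le q\le1/T_-$ and $|p|\le C/E$. A subsolution is therefore globally Lipschitz on $\{E\ge E_0/2\}$ for each $E_0>0$. Let $U^\theta$ be its mollification at a scale $\theta<E_0/2$. On $\{E\ge E_0\}$ the derivatives of $U^\theta$ are bounded, and $|U^\theta-U|\le C_{E_0}\theta$. For any $c\ge0$, Jensen's inequality gives

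$$H(x,E,\nabla U)\le-c\ \text{ a.e.}\quad\Longrightarrow\quad H(x,E,\nabla U^\theta)\le-c+C_{E_0}\theta\ \text{ on }\{E\ge E_0\}.\tag{4.2}$$

**Lemma 4.1.**

*(a) We have $E/T_{\max}\le S\le E/T(x)$, and $S/E\to1/T_{\max}$ as $E\to\infty$. If $\nabla T(x)\ne0$, then $S(x,E)<E/T(x)$ for all $E>0$.*

*(b) $S$ is a subsolution.*

*(c) Every subsolution with $U\le CE$ satisfies $U\le S$.*

*Proof.* (a) We have $\ell(x,a)\ge a_+/T(x)$, with equality at $a=\rho(x)$. This gives the lower bound. The path that rests at $x$ with $\dot Y=\rho(x)$ gives the upper bound.

A path can also reach the energy $E$ at a point $y$ and then move to $x$ with speed $E$ at constant energy. This costs at most $E/T(y)+C|x-y|/E$, which gives the limit.

If $\nabla T(x)\ne0$, choose $y$ close to $x$ such that $T(y)>T(x)$ and $T\ge T(x)$ on the segment $[y,x]$. Take $\dot Y=\rho(X)$, rest at $y$ until $Y=E/2$, and then move along the segment. For $|x-y|$ small, the path reaches $x$ before $Y=E$. Its cost is at most $E/(2T(y))+E/(2T(x))$.

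(b) Let $|y|<E$ and $a\in\mathbb R$. Prolonging paths by a short segment gives, for small $s>0$,

$$S(x+sy,E+sa)\le S(x,E)+\int_0^s\ell(x+s'y,a)\,ds'.$$

Any two nearby points are joined by such a segment, with $|y|\le E/2$, $|a|\le1$ and $s$ comparable to their distance. Thus $S$ is locally Lipschitz. At a point of differentiability we divide by $s$, let $s\to0$, and use (4.1).

(c) Take an admissible path ending at $(x,E)$, and let $0<E_0<E$. Let $s_0$ be the last time at which $Y=E_0$. By (4.1) and (4.2),

$$\frac d{ds}U^\theta(X,Y)\le\ell(X,\dot Y)+C_{E_0}\theta\qquad\text{a.e. on }[s_0,s_1].$$

Integrate and let $\theta\to0$ to obtain $U(x,E)\le CE_0+\int_0^{s_1}\ell\,ds$. Now let $E_0\to0$ and minimize over paths. ∎

## 5. Proof of Proposition 2.1

Fix $t_0\in(0,t_*]$. The case $w=0$ follows from (3.8), so we consider $E>0$. We write $H_t$ for the Hamiltonian with coefficients taken at time $t$.

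### 5.1. Upper Bound on the Distribution

Let $\kappa\in(0,1)$ be small and $m$ large. Set

$$U=(1-\kappa)\min\{S(t_0,\cdot,\cdot),m\}+\tfrac12\kappa q_0E,\qquad E_0=\kappa T_-,\qquad E_1=2m/q_0.$$

The function $\min\{S,m\}$ is a subsolution, because almost everywhere its gradient is $\nabla S$ or $0$. Also $H_{t_0}(x,E,0,q_0/2)\le-\rho_-q_0/4$. By convexity,

$$H_{t_0}(x,E,\nabla U)\le-3c\quad\text{a.e.},\qquad c:=\kappa\rho_-q_0/12.$$

Furthermore $U\le\kappa$ at $E=E_0$, and $U\le q_0E_1$ for $E\le E_1$.

By (4.2), we can fix $\theta$ and then $\tau\in(0,t_0)$ such that

$$|U^\theta-U|\le\kappa,\qquad H_t(x,E,\nabla U^\theta)\le-c\qquad\text{for }E\ge E_0,\quad|t-t_0|\le\tau.$$

On the shell $t_0-\tau\le t\le\min\{t_0+\tau,t_*\}$, $E_0\le E\le E_1$, define

$$\varphi=U^\theta-2\kappa-q_0E_1\frac{(t-t_0)^2}{\tau^2},\qquad W=C_1e^{-\lambda^2\varphi}.$$

Lemma 3.4 with $G=0$ gives $\mathcal L_0W\ge c'\lambda^3W$ for some $c'>0$. By (3.5), $\varepsilon^{-1}f\to0$ uniformly on the shell. Hence $\mathcal LW\ge0$.

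We have $\varphi\le0$ where $E=E_0$ or $t=t_0-\tau$, and $\varphi\le q_0E$ where $E=E_1$. By (3.5), $f\le W$ on the parabolic boundary, and therefore on the whole shell. It follows that

$$\underline\psi(t_0,x,w)\ge(1-\kappa)\min\{S(t_0,x,E),m\}-3\kappa\qquad\text{for }E_0<E<E_1.$$

Letting $m\to\infty$ and $\kappa\to0$ proves $\underline\psi\ge S$.

### 5.2. Lower Bound on the Distribution

Write $z=(x,E)$ and define

$$V(t,z)=\max_{|w|^2=2E}\overline\psi(t,x,w).$$

This function is upper semicontinuous, and $0\le V\le q_1E$. We show that $V(t_0,\cdot)$ is a viscosity subsolution of $H_{t_0}\le0$.

Let $\varphi(z)$ be smooth. Suppose that $V(t_0,\cdot)-\varphi$ has a strict maximum, equal to zero, at the center $z_0$ of a closed ball $\mathcal B\subset\mathbb R^3\times(0,\infty)$. Choose $n\in\mathbb S^2$ with $n\cdot\nabla_x\varphi(z_0)=|\nabla_x\varphi(z_0)|$. Fix $\Lambda$ so large that

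$$\frac{\rho\Lambda}{2E}>E|\nabla_x\varphi|+\rho|\varphi_E|\qquad\text{on }[0,t_*]\times\mathcal B.\tag{5.1}$$

With $G_j$ from (3.10), put

$$\psi_j=\varphi(z)+j(t-t_0)^2-G_j(\omega\cdot n).$$

**Step 1: Contact points.** Take a sequence $\varepsilon\to0$ along which the upper limit $V(t_0,z_0)$ is realized. For fixed $j$, maximize $\psi^\varepsilon-\psi_j$ over the compact set where $t_0/2\le t\le t_*$ and $z\in\mathcal B$. Along a subsequence the maximizers converge to a point $(t_j,z_j,\omega_j)$. Since $-\Lambda/j\le G_j<0$,

$$V(t_j,z_j)-\varphi(z_j)-j(t_j-t_0)^2\ge-\Lambda/j.$$

The function $V$ is bounded on this set, so $t_j\to t_0$ as $j\to\infty$. Upper semicontinuity and the strictness of the maximum then give $z_j\to z_0$.

For large $j$ and small $\varepsilon$ in the subsequence, the maximizer therefore has $t>t_0/2$, with $z$ interior to $\mathcal B$. At this point a positive multiple $W$ of $e^{-\lambda^2\psi_j}$ touches $f$ from below. Thus

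$$\partial_t(f-W)\le0,\qquad\nabla_{x,\xi}(f-W)=0,\qquad\nabla_\xi^2(f-W)\ge0.$$

These relations also hold when $t=t_*$. They give $\mathcal L_0W\ge\mathcal L_0f\ge0$. Hence the right side of (3.9), computed for $\psi_j$, is nonpositive at the maximizer.

**Step 2: Selection of the direction.** Let $\varepsilon\to0$ with $j$ fixed. The term containing $\lambda^2$ in (3.9) is nonnegative, and all the others are bounded. Since $G_j'>0$, we must have $\mu_j:=\omega_j\cdot n=\pm1$. Dropping the $\lambda^2$ term, we obtain at $(t_j,z_j)$

$$\mu_jE\,n\cdot\nabla_x\varphi+\rho(T\varphi_E^2-\varphi_E)-\frac{\rho}{2E}\,\mu_jG_j'(\mu_j)\le0.$$

The value $\mu_j=-1$ contradicts (5.1). Thus $\mu_j=1$. Since $G_j'(1)\to0$, letting $j\to\infty$ gives

$$H_{t_0}(z_0,\nabla\varphi(z_0))\le0.$$

**Step 3: Conclusion.** The inequality $H\le0$ bounds $(p,q)$ locally uniformly in $z$. By standard properties of viscosity subsolutions [2, Chapter 2], $V(t_0,\cdot)$ is locally Lipschitz and satisfies $H_{t_0}\le0$ wherever it is differentiable. Lemma 4.1(c) yields $\overline\psi\le V\le S$ at time $t_0$. ∎

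## 6. Proof of Theorem 1.3

We now have $\delta\le C\varepsilon^{1/2}$.

### 6.1. Equation for the Ratio

For a classical function $k(t,x,\xi)$, put

$$\mathcal Pk=\frac{\varepsilon r^3}{\rho M}\mathcal L(Mk),\qquad[k]_1=|k|+|\partial_tk|+|\nabla_xk|+r|\nabla_\xi k|,\qquad[k]_2=r|\nabla_\xi k|+r^2|\nabla_\xi^2k|.$$

**Lemma 6.1.** *For $t\ge\varepsilon$ and $1\le r\le\lambda$,*

$$\mathcal Pk=2r\partial_rk-\Delta_\omega k-12\varepsilon r^6(g\cdot\omega)k+O\big(\varepsilon^{1/2}r^2[k]_1+r^{-2}[k]_2+\varepsilon r^5|k|\big).\tag{6.1}$$

*Proof.* We compute

$$\frac{\mathcal L(Mk)}M=\mathcal Dk+k\,\mathcal D\log M-\frac1\varepsilon\Big[A:\nabla_\xi^2k-\frac2TA\xi\cdot\nabla_\xi k\Big]-\frac k\varepsilon\Big[\frac{A\xi\cdot\xi}{T^2}-\frac{\operatorname{tr}A}T+8\pi f\Big].$$

Here $|\mathcal Dk|\le Cr[k]_1$ and $\mathcal D\log M=-12\rho r^3g\cdot\omega+O(r^2)$. The last bracket vanishes when $(A,f)$ is replaced by $(A_M,M)$. By (3.3) and (3.5), it is therefore $O(\delta/r)$.

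Replacing $A$ by $A_M$ in the first bracket costs $O(\delta r^{-3}[k]_2+\delta r^{-2}[k]_1)$. After this replacement, (3.1) shows that the bracket equals

$$\alpha_1\partial_r^2k+\alpha_2\Big(\frac2r\partial_rk+\frac{\Delta_\omega k}{r^2}\Big)-\frac{2\alpha_1r}T\partial_rk=\frac\rho{r^3}\Big(\Delta_\omega k-2r\partial_rk+O(r^{-2}[k]_2)\Big).$$

Multiply by $\varepsilon r^3/\rho$, and use $\delta\le C\varepsilon^{1/2}\le Cr^{-2}$ and $\varepsilon r^4\le\varepsilon^{1/2}r^2$. ∎

The next lemma removes the need for sharp information at the initial time and at the outer radius of a shell. Define $\Gamma>1$ by $q_0\Gamma^2/4=1+1/(2T_-)$.

**Lemma 6.2.** *There is a constant $R_0$ with the following property. Let $0<\tau\le t_0/2$, let $\varepsilon$ be small depending on $\tau$, and let $R_0\le r_1<r_2\le\lambda/\Gamma$. Suppose that $Z$ is classical on the shell $t_0-\tau\le t\le t_0$, $r_1\le r\le\Gamma r_2$, with*

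$$\mathcal LZ\ge0,\qquad|Z|\le C_2e^{-q_0r^2/2},\qquad Z\ge0\ \text{ at }r=r_1.$$

*Then $Z\ge-CC_2e^{-r_2^2}M$ for $t=t_0$ and $r_1\le r\le r_2$.*

*Proof.* Let

$$W=C_2\exp\Big(-\frac{q_0r^2}4-\frac{q_0\Gamma^2r_2^2}4\cdot\frac{t-t_0+\tau}\tau\Big).$$

For $R_0$ large, (3.5) and (3.7) give

$$\mathcal LW/W\ge\frac c{\varepsilon r}-C(1+\tau^{-1})\lambda^2\ge0.$$

Since $Z+W\ge0$ on the parabolic boundary, the same holds in the shell. For $t=t_0$ and $r\le r_2$, the choice of $\Gamma$ gives $W\le CC_2e^{-r_2^2}M$. ∎

### 6.2. Proof of Part (i)

Put $r_2=L\varepsilon^{-1/6}$ and $\sigma=\varepsilon^{1/3}r^2$. We work in $1\le r\le\Gamma r_2$, where $\sigma\le\Gamma^2L^2$. In this range

$$\varepsilon^{1/2}r^2+\varepsilon r^5\le C\varepsilon^{1/6}\sigma.$$

Let $k=\mathfrak h(\varepsilon r^6g,\omega)$. By (A.1), the three main terms in (6.1) cancel. Since $[k]_1\le C$ and $[k]_2\le C\sigma^3$, we get

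$$|\mathcal Pk|\le C\varepsilon^{1/6}\sigma.$$

Take $\Lambda=1+12\Gamma^4L^4\sup|g|$. By (6.1),

$$\mathcal Pe^{\Lambda\sigma}\ge\big[4\Lambda-12\sigma^2|g|-C_\Lambda(\varepsilon^{1/6}+r^{-2})\big]\sigma e^{\Lambda\sigma}\ge\sigma\qquad\text{for }r\ge R,$$

where $R\ge R_0$ is a large constant. For $r\le R$, (3.5) gives $|f/M-k|\le C\varepsilon^{1/2}$.

Hence, for large $C_3$, both functions

$$Z^\pm=C_3\,\varepsilon^{1/6}Me^{\Lambda\sigma}\pm(Mk-f)$$

satisfy the hypotheses of Lemma 6.2 with $r_1=R$, $\tau=t_1/2$ and any $t_0\ge t_1$. The lemma gives $|f/M-k|\le C\varepsilon^{1/6}$ for $r\le r_2$. ∎

### 6.3. Proof of Part (ii)

Fix $(t_0,x_0)$ with $t_0>0$, and fix $\kappa>0$. Write $g(t_0,x_0)=g_0=|g_0|n$ with $n\in\mathbb S^2$, and put $\mu=\omega\cdot n$. Take $G=G_j$ in (3.10), with $\Lambda=12|g_0|+1$ and $j$ so large that $|G|\le\kappa$ and $G'(1)\le\kappa$. Define

$$a^+=\sqrt{|g|^2+\kappa^2}+\kappa,\qquad a^-=|g_0|-2\kappa-\sqrt{|g-g_0|^2+\kappa^2}+G(\mu).$$

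Put $s=\varepsilon r^6$ and $k^\pm=e^{sa^\pm}$.

In the region $s\ge1$, $r\le\Gamma r_\varepsilon$, we have $[k^\pm]_1\le Csk^\pm$ and $[k^\pm]_2\le Cs^2k^\pm$. Since $\varepsilon r_\varepsilon^4\to0$, the error in (6.1) is $o(1)sk^\pm$. Therefore

$$\frac{\mathcal Pk^+}{sk^+}\ge12\kappa+o(1),$$

$$\frac{\mathcal Pk^-}{sk^-}\le12|g_0|(1-\mu)-24\kappa+2\mu G'-(1-\mu^2)G''-s(1-\mu^2)G'^2+o(1).$$

In the second inequality, the sum of the first four terms is at most $-22\kappa$ at $\mu=\pm1$. Away from these two points the term containing $s$ dominates when $s$ is large. Thus there is $s_0\ge1$, independent of $\varepsilon$, such that

$$\mathcal Pk^-\le0\le\mathcal Pk^+\qquad\text{for }s\ge s_0,\quad r\le\Gamma r_\varepsilon.$$

Part (i) and (A.2) give $ck^-\le f/M\le Ck^+$ at $s=s_0$, for $t\ge t_0/2$. Since $s=o(r^2)$, we also have $Mk^\pm\le Ce^{-q_0r^2/2}$. Apply Lemma 6.2 to $CMk^+-f$ and to $f-cMk^-$, with $r_1=(s_0/\varepsilon)^{1/6}$ and $r_2=r_\varepsilon$. At $t=t_0$ and $r=r_\varepsilon$ we obtain

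$$ck^--Ce^{-r_\varepsilon^2}\le f/M\le Ck^++Ce^{-r_\varepsilon^2}.$$

The terms $e^{-r_\varepsilon^2}$ are negligible because $s=o(r_\varepsilon^2)$. At $(t_0,x_0)$ we have $a^-\ge|g_0|-4\kappa$ and $a^+\le|g_0|+2\kappa$. Take logarithms, divide by $\varepsilon r_\varepsilon^6$, and let $\varepsilon\to0$ and then $\kappa\to0$. ∎

## 7. Boltzmann Equation

We now prove Proposition 2.2. Write $F=F^\varepsilon$. The hypothesis implies that $F/M\to1$ uniformly for bounded $v$, and that

$$\big|\nu-\rho|v|\big|\le C+o(1)|v|.\tag{7.1}$$

We use Carleman's representation (see [12]): for $\Theta\ge0$,

$$\frac1{4\pi}\iint|v-v_*|\,\Theta(v',v_*')\,d\sigma\,dv_*=\frac1\pi\int_{\mathbb R^3}\frac1{|v-v'|}\int_{\Pi(v,v')}\Theta(v',v_*')\,dv_*'\,dv'.\tag{7.2}$$

Here $\Pi(v,v')$ is the plane through $v$ orthogonal to $v-v'$.

### 7.1. Upper Bound on the Distribution

The following estimate is a form of the classical gain from large polynomial weights, as in [1].

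**Lemma 7.1.** *Let $k>3$, $R\ge1$ and $\gamma\in L^1(\mathbb R^3)$. Suppose that $0\le Z\le N\langle v\rangle^{-k}$ everywhere, and that $Z\le\gamma$ for $|v|\le R$. Then, for $|v|$ large depending only on $k$ and $R$,*

$$Q^+(Z,Z)(v)\le\Big(\frac{8\|\gamma\|_{L^1}}{k-2}+C_kNR^{3-k}\Big)N\langle v\rangle^{1-k}.$$

*Proof.* By symmetry we may restrict the integral to $|v'|\le|v_*'|$, at the cost of a factor $2$. Then $|v_*'|^2\ge|v|^2/2$. On any plane, the integral of $\langle\cdot\rangle^{-k}$ over the points of norm at least $d$ is at most $\frac{2\pi}{k-2}(1+d^2)^{1-k/2}$.

If $|v'|\le R$, the squared distance from the origin to $\Pi(v,v')$ is at least $|v|^2-R^2$. By (7.2), this part is at most

$$\frac{4N\|\gamma\|_{L^1}}{k-2}\cdot\frac{(1+|v|^2-R^2)^{1-k/2}}{|v|-R}.$$

For $|v'|>R$, take $d^2=|v|^2/2$ and use Newton's theorem in the form

$$\int_{|v'|>R}\frac{\langle v'\rangle^{-k}}{|v-v'|}\,dv'\le\frac{C_kR^{3-k}}{|v|}.$$

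Adding the two parts proves the lemma. ∎

**Step 1: The weight.** Fix $t_0\in(0,t_*]$, $\kappa\in(0,1/4)$ and $m>0$. Let $S_m=\min\{S_B(t_0,\cdot,\cdot),m\}$. This function is concave and nondecreasing in $E$, and it vanishes at $E=0$. It is $1$-Lipschitz in $x$ for $d_{t_0}$, and $S_m\le E/T(t_0,x)$.

Choose $\tau\in(0,t_0)$ such that on $J=[t_0-\tau,\min\{t_0+\tau,t_*\}]$,

$$\rho(t,x)\ge(1-\kappa)\rho(t_0,x),\qquad\frac1{T(t,x)}\ge\frac{1-\kappa}{T(t_0,x)}.$$

Let $\chi:J\to[0,1]$ be smooth, with $\chi(t_0-\tau)=0$ and $\chi=1$ near $t_0$. Put $q=\min\{\kappa/T_+,c_0\}$. For $0\le a\le1-3\kappa$, define

$$\phi_a=\frac{a\chi(t)}\varepsilon S_m\big(x,\tfrac12\varepsilon|v|^2\big)+\tfrac12q|v|^2,\qquad Z_a=e^{\phi_a}F.$$

Then $\phi_a\le(1-2\kappa)|v|^2/(2T(t_0,x))$. Hence there is a Gaussian $\gamma(v)$, independent of $a$ and $\varepsilon$, with

$$2Me^{\phi_a}+e^{-c_0|v|^2/2}\le\gamma.$$

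For small $\varepsilon$, it follows that $Z_a\le\gamma$ on any fixed ball of velocities. The same bound holds for all $v$ whenever $a\chi(t)=0$.

By concavity and conservation of energy, $\phi_a(v)\le\phi_a(v')+\phi_a(v_*')$. Thus

$$e^{\phi_a}Q^+(F,F)\le Q^+(Z_a,Z_a).$$

Next, $S_m\le\min\{m,\varepsilon|v|^2/(2T_-)\}\le C\varepsilon^{1/2}|v|$. Almost everywhere along a characteristic, therefore,

$$\varepsilon\frac{d\phi_a}{dt}\le(1-3\kappa)\rho(t_0,x)|v|+C\varepsilon^{1/2}|v|.$$

Together with (7.1), this gives for large $|v|$ and small $\varepsilon$

$$\varepsilon\frac{dZ_a}{dt}\le-\kappa\rho_-\langle v\rangle Z_a+Q^+(Z_a,Z_a).\tag{7.3}$$

**Step 2: Continuity argument.** Choose $k>3$, $N_0$ and $R$, in this order, such that

$$\frac{8\|\gamma\|_{L^1}}{k-2}\le\frac{\kappa\rho_-}4,\qquad N_0=\sup\langle v\rangle^k\gamma,\qquad2C_kN_0R^{3-k}\le\frac{\kappa\rho_-}4.$$

Fix $R_1\ge R$ such that Lemma 7.1 and (7.3) apply for $|v|\ge R_1$. Then take $\varepsilon$ small, independently of $a$.

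Let $N(a)$ be the supremum of $\langle v\rangle^kZ_a$ over $J\times\mathbb R^6$. We have $N(0)\le N_0$. Since $|\phi_a-\phi_{a'}|\le m|a-a'|/\varepsilon$, the function $N$ is finite and continuous.

Suppose that $N(a)\le2N_0$. For $|v|\ge R_1$, Lemma 7.1 and (7.3) give

$$\varepsilon\frac{dZ_a}{dt}\le\kappa\rho_-\langle v\rangle\big(N_0\langle v\rangle^{-k}-Z_a\big).$$

Since $Z_a\le\gamma$ at $t=t_0-\tau$, we get $Z_a\le N_0\langle v\rangle^{-k}$. For $|v|\le R_1$ this holds because $Z_a\le\gamma$. Hence $N(a)\le N_0$.

By continuity, $N(1-3\kappa)\le N_0$. Thus $\underline\psi\ge(1-3\kappa)S_m$ at time $t_0$. Letting $m\to\infty$ and $\kappa\to0$ gives $\underline\psi\ge S_B$.

### 7.2. Lower Bound on the Distribution

Integrate (1.6) along a characteristic for a time $\varepsilon/\langle v\rangle$. By (7.1), for $t\ge\varepsilon$,

$$F(t,x,v)\ge\frac c{\langle v\rangle}\inf\big\{Q^+(F,F)(t',x',v):\ t'\le t,\ |t-t'|\le\varepsilon,\ |x-x'|\le\varepsilon\big\}.\tag{7.4}$$

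**Step 1: Heating.** We claim that

$$\overline\psi(t_0,x_0,w)\le\frac{|w|^2}{2T(t_0,x_0)}.\tag{7.5}$$

We use a spreading iteration in the spirit of [25, 23], arranged so that the temperature is preserved.

Let $\beta>1/T(t_0,x_0)$ and $\underline F(v)=\exp(-\beta|v|^2/2+|v|)$. Put

$$\mathcal U_j=\big\{(t,x):\ t\le t_*,\ |t-t_0|+|x-x_0|\le d_0-2j\varepsilon\big\},$$

where $d_0<t_0/2$ is so small that $\sup_{\mathcal U_0}1/T<\beta$. For $R$ large, $\underline F\le M/2$ on $\mathcal U_0\times\{|v|\ge R\}$. We prove by induction that

$$F\ge\underline F\qquad\text{on }\mathcal U_j\times\{R\le|v|\le3R(10/9)^j\}.\tag{7.6}$$

For $j=0$ this holds when $\varepsilon$ is small. In the induction step we may assume $|v|>3R$. Restrict $Q^+$ to $|v_*|\le1$ and $|\sigma\cdot v|\le|v|/2$. For $R$ large, both $|v'|^2$ and $|v_*'|^2$ then lie in $[\frac15|v|^2,\frac45|v|^2]$, so the induction hypothesis applies to them. Moreover,

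$$|v|^2\le|v'|^2+|v_*'|^2\le|v|^2+1,\qquad|v'|+|v_*'|\ge\sqrt{7/5}\,|v|\ge\tfrac{11}{10}|v|.$$

By (7.4), $F\ge c\,e^{-\beta/2}e^{|v|/10}\underline F$. This exceeds $\underline F$ if $R$ was chosen large, which proves (7.6).

Speeds of order $\varepsilon^{-1/2}$ are reached after $O(\log(1/\varepsilon))$ steps. At that stage $\mathcal U_j$ still contains a fixed neighborhood of $(t_0,x_0)$. For $|v|\le R$ we have $F\ge M/2$. Letting $\beta\downarrow1/T(t_0,x_0)$ gives (7.5).

**Step 2: Free flight.** Let $w\ne0$ and $y=x-sw$ with $s>0$. Drop $Q^+$ in (1.6) and integrate for a time $s\varepsilon^{1/2}$. By (7.1),

$$\overline\psi(t,x,w)\le\overline\psi(t,y,w)+\int_{[y,x]}\rho(t,X)\,|dX|.\tag{7.7}$$

**Step 3: Deflection.** Let $w\ne0$ and $w\cdot(w'-w)=0$. We claim that

$$\overline\psi(t,x,w)\le\overline\psi(t,x,w').\tag{7.8}$$

Suppose that $\varepsilon^{1/2}v\to w$. In (7.2) keep only $|v'|\le1$, where $F\ge c$. The plane $\Pi(v,v')$ passes within $o(\varepsilon^{-1/2})$ of $\varepsilon^{-1/2}w'$, uniformly in $v'$. Keep only the unit disc in this plane centered at the closest point.

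By (7.4), $F(t,x,v)$ is at least $c\langle v\rangle^{-2}$ times the infimum of $F$ over these discs, at times and positions within $\varepsilon$ of $(t,x)$. On the discs, $\varepsilon^{1/2}v_*'\to w'$ uniformly. This proves (7.8).

If $w'$ makes an angle $\vartheta<\pi/2$ with $w$, the condition in (7.8) reads $|w'|=|w|/\cos\vartheta$. Any rotation can be divided into $N$ equal parts, and $\cos(\pi/N)^{-N}\to1$. Consequently, for every $\kappa>0$ and every prescribed direction, there is $w'$ in that direction with

$$|w|\le|w'|\le(1+\kappa)|w|,\qquad\overline\psi(t,x,w)\le\overline\psi(t,x,w').\tag{7.9}$$

**Step 4: Conclusion.** Let $w\ne0$, and take a polygonal path from $y$ to $x$ with $n$ segments. Follow it backward from $x$, using (7.9) to align the velocity with each segment and (7.7) to cross it. Apply (7.5) at $y$. This gives

$$\overline\psi(t,x,w)\le(1+\kappa)^{2n}\frac{|w|^2}{2T(t,y)}+\int\rho(t,X)\,|dX|.$$

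Let $\kappa\to0$, and minimize over the path and over $y$. We obtain $\overline\psi\le S_B$. The case $w=0$ is contained in (7.5). This completes the proof of Proposition 2.2. ∎

### 7.3. Proof of Corollary 1.6

Choose $x$ with $T_{\max}(t)>2T(t,x)$, and let $\mathcal S$ denote $S$ or $S_B$. By Lemma 4.1(a) or (1.9), $\mathcal S(t,x,E)/E\to1/T_{\max}(t)$ as $E\to\infty$. Hence

$$\mathcal S(t,x,E)<\frac E{2T(t,x)}$$

for some $E$. Choose $w$ with $|w|^2=2E$. Theorem 1.2 or Theorem 1.5 gives $M^{-1/2}F^\varepsilon\ge e^{2c\lambda^2}$ at time $t$, for all $(x',v)$ such that $(x',v/\lambda)$ lies in a fixed neighborhood of $(x,w)$. Since $M^{1/2}$ is bounded, the $L^p$ estimate follows.

If the left side of (1.3) or (1.8) tended to zero, the hypothesis of Theorem 1.2 or Theorem 1.5 would hold. The estimate just proved would then give a contradiction. ∎

## Appendix A. The Transition Profile

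**Lemma A.1.** *The series (1.5) defines a smooth function on $\mathbb R^3\times\mathbb S^2$. It satisfies $\mathfrak h=1+\frac67y\cdot\omega+O(|y|^2)$ and*

$$y\cdot\nabla_y\mathfrak h=\tfrac1{12}\Delta_\omega\mathfrak h+(y\cdot\omega)\mathfrak h,\tag{A.1}$$

$$e^{-|y|}\le\mathfrak h\le e^{|y|}.\tag{A.2}$$

*Proof.* By induction, $\mathfrak h_n$ is a homogeneous polynomial of degree $n$ in $y$ and a spherical polynomial of degree at most $n$ in $\omega$. By the maximum principle, $(n-\frac1{12}\Delta_\omega)^{-1}$ has norm at most $1/n$ on $L^\infty(\mathbb S^2)$. Hence $|\mathfrak h_n|\le|y|^n/n!$, which gives the upper bound in (A.2).

By the Markov–Bernstein inequalities, each derivative costs a factor $O(n^2)$ on bounded sets. The series thus converges locally uniformly with all derivatives, and (A.1) follows term by term. Since $\Delta_\omega\omega=-2\omega$, we have $\mathfrak h_1=\frac67y\cdot\omega$.

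For fixed $y$, the function $k(s,\omega)=\mathfrak h(sy,\omega)$ solves

$$s\,\partial_sk=\tfrac1{12}\Delta_\omega k+s(y\cdot\omega)k,\qquad k(0,\cdot)=1.$$

For $0<\kappa<1$, the function $(1-\kappa)e^{-s|y|}$ is a subsolution and lies below $k$ for small $s>0$. By parabolic comparison it lies below $k$ at $s=1$. Letting $\kappa\to0$ gives the lower bound in (A.2). ∎
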